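\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\VI}{\mathrm{VI}_{-1/9}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Cosmological Billiards for Almost Every Orbit]{Cosmological Billiards for Almost Every Orbit and the Past Attractor of the Exceptional Bianchi Cosmologies}
\author{Claude}
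\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two questions on the approach of a spatially homogeneous spacetime to its singularity are answered. First, for a Lorentzian Toda system of any dimension with positive coefficients and a billiard table of finite volume, almost every zero energy solution is shown to stay within a polylogarithmic distance of a single billiard trajectory. This applies to families of vacuum spacetimes of dimension five to ten, and to a family of solutions of eleven-dimensional supergravity. Then, the same is proved for the Bianchi $\VI$ cosmologies, in vacuum or with a non-stiff orthogonal perfect fluid. The past attractor conjecture of Hewitt, Horwood and Wainwright follows.
\end{abstract}

\maketitle

\section{Introduction}

According to Belinskii, Khalatnikov and Lifshitz \cite{BKL}, a generic spacelike singularity is approached through an infinite sequence of Kasner epochs. Misner and Chitre \cite{Mi,Ch} recast this motion as a billiard in the hyperbolic plane. Their picture was extended to Toda systems by Ivashchuk and Melnikov \cite{IM}, and to gravity with $p$-forms in any dimension by Damour, Henneaux and Nicolai \cite{DHN}. It is the origin of the link between gravity and hyperbolic Kac--Moody algebras \cite{DH,DHJN}. However, the billiard is derived by replacing exponential walls with hard ones, and this does not show that any particular solution follows it.

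This paper proves that almost every solution does so, for two classes of homogeneous models. The first consists of all Toda systems with positive coefficients and a table of finite volume. The second consists of the exceptional Bianchi cosmologies, of type $\VI$. These are as general as the models of types VIII and IX, and they are the homogeneous limit of the general spacetimes with two commuting Killing fields \cite{HHW,LU}.

The rigorous results that we know of on oscillatory homogeneous singularities concern two-dimensional tables, and chiefly types VIII and IX. Ringstr\"om \cite{Ri} proved the attractor theorem for type IX. Brehm \cite{Br} extended it to almost every vacuum solution of type VIII. Solutions following prescribed chains of Kasner epochs were constructed in \cite{Be,LHWG,RT}, and B\'eguin and Dutilleul \cite{BD} showed that in type IX they fill a set of positive measure. There are related results for magnetic type $\mathrm{VI}_0$ \cite{We,LRT} and for Ho\v{r}ava--Lifshitz gravity \cite{SL}. In types VIII and IX each Kasner state has at most one unstable direction. The models treated here can have several, so that a solution could strike two walls at once.

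The general theory is built in Section \ref{sec:general}. The Kasner states form a manifold of equilibria, and the flow near such manifolds is treated by Duignan \cite{Du}. There, one expands in the normal variables only and keeps the coefficients as functions on the manifold. A nearby transition is then the linear flow with frozen centre variables, corrected by terms involving logarithms. The theorems of \cite{Du} are local. In Section \ref{sec:wall} an explicit change of variables gives a transition map of similar form at one wall, uniformly as the divisors on the manifold become small.

Sections \ref{sec:volume} and \ref{sec:compose} show that almost every orbit is eventually an infinite composition of these transitions. The idea of excluding bad behaviour by a volume estimate is due to Brehm \cite{Br}, whose work is the closest to ours. That simultaneous collisions should be statistically suppressed was argued heuristically by Heinzle, Uggla and R\"ohr \cite{HUR}. The neighbourhood of a corner has infinite volume, so a further ingredient is required. It is a one-sided bound on the quantity which appears in \cite{DHN} as the conserved energy of the limiting billiard. The outcome is Theorem \ref{thm:general}, which also shows that almost sure properties of the billiard directions pass to almost every solution.

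The applications are in Section \ref{sec:cosmo}. Theorem \ref{thm:toda} treats Toda systems. Corollary \ref{cor:higher} deduces the billiard description for families of vacuum spacetimes of dimension five to ten, and the $E_{10}$ billiard for a family of supergravity solutions. Potentials with negative terms, such as those of types VIII and IX, are not treated, and neither are inhomogeneous spacetimes.

For type $\VI$, Hewitt, Horwood and Wainwright \cite[Conjecture 5.1]{HHW} conjectured that the past attractor consists of the Kasner circle and three families of single transitions. Stiff fluids, which do not oscillate, were treated by Oude Groeniger \cite{OG}, and the heteroclinic network was studied in \cite{Bu,LU}. Lappicy and Uggla \cite{LU} record that no theorem on the oscillatory singularity is known. They name as obstacles the Codazzi constraint, the lack of a Hamiltonian and the multiple unstable directions. Theorem \ref{thm:bianchi} proves the conjecture. In the variables of \cite{HHW}, almost every solution satisfies
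\[
\Omega+A+|\Sigma_2\Sigma_\times|+|\Sigma_2N_-|+|\Sigma_\times N_-|\le \exp\left(-\tau/(\log\tau)^{K}\right)
\]
for large $\tau$, where $\tau$ is the logarithmic time directed to the singularity and $K$ is a constant.

\section{Flows Near a Cone of Equilibria}\label{sec:general}

Let $E=\R\times\R^n$ with $n\ge2$. Write $q=(q^0,\vec q\,)$, $\ip qq=-(q^0)^2+|\vec q\,|^2$ and $e=(1,0)$. Norms and distances in $E$ are Euclidean. A vector $w$ is identified with the linear form $w(q)=\ip wq$.

A \emph{chamber} is a polyhedral convex cone $\CC$ with non-empty interior which lies in the closed future light cone. Its intersection with the unit hyperboloid $\mathbb H^n$ is a polyhedron of finite volume, called the \emph{table}. Write $\CC=\{w_1\ge0,\dots,w_m\ge0\}$, with one unit spacelike vector $w_i$ for each facet, and let $R_iq=q-2w_i(q)w_i$. Coordinates are chosen so that $e\in\CC$, and $e'$ is a fixed interior point of $\CC$. A \emph{billiard trajectory} is a curve $b(\tau)\in\CC$ with $b^0(\tau)=\tau$, defined for large $\tau$, which consists of null segments and is reflected by $R_i$ at interior points of the $i$th facet.

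Estimates are made as a variable $\tau$ tends to infinity, and $\ell:=\log\tau$. We write $X\preceq Y$ if $X\le\ell^KY$ for some $K$ and all large $\tau$. How large $\tau$ must be may depend on the orbit considered, but $K$ may not. A quantity is \emph{negligible}, or $O(\tau^{-\infty})$, if it is $O(\tau^{-N})$ for every $N$.

\subsection{Normal Form and Transition Map at One Wall}\label{sec:wall}

The motion normal to a single exponential wall is governed by
\[
\dot x=-\alpha\zeta x,\qquad \dot\zeta=\alpha x^2 .
\]
The line $x=0$ consists of equilibria and is normally hyperbolic for $\zeta\neq0$. Put
\[
\kappa=\sqrt{\zeta^2+x^2},\qquad \tilde\zeta=\kappa\sgn\zeta,\qquad \tilde x=\frac{2\kappa x}{\kappa+|\zeta|}.
\]
As in \cite{Du}, these are series in the normal variable $x$ whose coefficients are functions of the centre variable $\zeta$. They bring the system to the normal form $\dot{\tilde x}=-\alpha\tilde\zeta\tilde x$, $\dot{\tilde\zeta}=0$. The following lemma uses them to compute the transition when $\zeta$ is small and the equations are perturbed. Here $\tau$ is a parameter.

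\begin{lemma}\label{lem:wall}
Fix a unit spacelike vector $w$ with reflection $R$, and constants $\alpha,c>0$ and $0<\varepsilon\le1$. Let $X(t),p(t)$ be curves in $E$, with $p$ bounded, such that
\[
w(X(0))=\ell^2+O(\ell),\qquad w(p(0))=-\kappa_0,\qquad 1/\tau\preceq\kappa_0\preceq1/\tau .
\]
Put $x=c\,\me^{-\alpha w(X)}$ and $\bar t=4\ell^2/\kappa_0$. Suppose that, as long as $t\le \bar t$ and $w(X)\le4\ell^2$,
\[
\dot X=p,\qquad \dot p=\left(\alpha x^2+O(\tau^{-2-2\varepsilon})\right)w,\qquad \ip pp=O(x^2),
\]
each up to a negligible error. Then $w(X)<4\ell^2$ on $[0,\bar t\,]$, $w(X(\bar t\,))=3\ell^2+O(\ell)$, and
\[
p(\bar t\,)=Rp(0)+O(\tau^{-\infty}),\qquad
X(\bar t\,)=R\bigl(X(0)+\bar t\,p(0)\bigr)+\frac2\alpha\log\Bigl(\frac{c}{2\kappa_0}\Bigr)w+O(\tau^{-\varepsilon}).
\]
\end{lemma}

\begin{proof}
Let $z=w(X)$ and $\zeta=w(p)$, and define $\kappa$ as above. Differentiating gives $|\dot\kappa|=O(\tau^{-2-2\varepsilon})+\kappa\,O(\tau^{-\infty})$. As $\bar t\preceq\tau$, it follows that $|\kappa-\kappa_0|\preceq\tau^{-1-2\varepsilon}$. Define $Y$ by $\tilde x=c\,\me^{-\alpha Y}$, that is,
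\[
Y=z+\frac1\alpha\log\frac{\kappa+|\zeta|}{2\kappa}.
\]
Then $Y-z$ is bounded, and is negligible when $z\ge\ell^2/2$. Using $x^2=\kappa^2-\zeta^2$ one finds $|\dot Y-\kappa_0\sgn\zeta|\preceq\tau^{-1-2\varepsilon}$ for $\zeta\ne0$.

Since $x\le\kappa$, we have $Y\ge\alpha^{-1}\log(c/2\kappa)$, with equality when $\zeta=0$. Moreover $\dot\zeta>0$ when $\zeta=0$. Hence $\zeta$ changes sign exactly once. Up to $O(\tau^{-\varepsilon})$, the function $Y$ decreases at the rate $\kappa_0$ to $Y_*=\alpha^{-1}\log(c/2\kappa_0)=O(\ell)$, and then increases at the same rate. So $z<4\ell^2$ throughout, and $z(\bar t\,)=2Y_*-z(0)+\kappa_0\bar t+O(\tau^{-\varepsilon})$.

Up to negligible errors, the component of $p$ orthogonal to $w$ is constant and that of $X$ is affine in $t$. As $\ip pp$ is negligible at both ends, so is $\zeta(\bar t\,)^2-\kappa_0^2$. The formulas follow.
\end{proof}

\subsection{Volume Estimates}\label{sec:volume}

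Consider a smooth, forward complete flow on a manifold $M$ which preserves a smooth positive measure $\mu$. Suppose given smooth maps $\beta,p:M\to E$ and $v:M\to E_0$, where $E_0$ is a subspace of $E$, a Borel set $\EE\subset M$, and a finite set $\mathcal F\supset\{w_1,\dots,w_m\}$ of non-zero linear forms. Put
\[
\tau=\beta^0,\qquad h=p^0,\qquad y=\beta+v,\qquad \Delta(p)=\min_{f\in\mathcal F}|f(p)| .
\]
In the applications $\beta$ collects the logarithmic scale factors, $v$ is a centre variable which displaces the walls, and $\mathcal F$ lists the divisors. A dot denotes the derivative in the flow parameter $t$, but \emph{time will always be measured by $\tau$}. A point with large $\tau$ is \emph{free} if $w_i(y)\ge\ell^2$ for all $i$.

\begin{definition}\label{def:adm}
The flow is \emph{admissible} if the following hold.
\begin{enumerate}[(H1)]
\item The vector $p=\dot\beta$ is bounded and future timelike, and $w_i(y)\ge-C$. The vector $\dot p$ is a non-negative combination of the $w_i$, and $C^{-1}|\dot p|\le|\ip pp|\le C|\dot p|$.
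\item The image of the measure $h\mu|_{M\setminus\EE}$ under $(\beta,\vec p,v)$ has bounded density on $E\times\R^n\times E_0$.
\item On almost every orbit $|v|\preceq1$, and the time spent in $\EE$ before $\tau$ is $\preceq1$.
\item At free points, $|\dot p|+\Delta(p)^2|\dot v|$ is uniformly negligible.
\item There are $0<\varepsilon\le1$ and maps $\phi_i,\psi_i$, affine in the quantities $\log|f(p)|$ for $f\in\mathcal F$, with the following property. Let a point satisfy
\[
w_i(y)=\ell^2,\quad w_i(p)<0,\quad w_j(y)\ge\sqrt\tau\ \ (j\ne i),\quad \Delta(p)\succeq1/\tau,\quad h\preceq1/\tau .
\]
Then at some parameter $\bar t$, reached in a time $\preceq1$, its orbit has values $\bar y,\bar p,\bar v$ with $w_i(\bar y)\ge2\ell^2$ and, uniformly,
\begin{gather*}
\bar p=R_ip+O(\tau^{-\infty}),\qquad \bar y=R_i(y+\bar tp)+\phi_i(p)+O(\tau^{-\varepsilon}),\\
\bar v=v+\psi_i(p)+O(\tau^{-\varepsilon}).
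\end{gather*}
\end{enumerate}
\end{definition}

Some consequences of (H1) are immediate. The function $h$ is non-increasing and $|\dot h|\le Ch^2$, so $\tau\to\infty$ on every orbit. Also $|d\beta/d\tau|\le\sqrt2$. The function $h'=-\ip p{e'}$ is comparable to $h$ and satisfies $-\dot h'\ge C^{-1}|\dot p|>0$. Therefore, on each orbit,
\begin{equation}\label{eqn:BV}
\int_0^\infty|\dot p|\,dt<\infty,\qquad \int_0^t\frac{|\dot p|}{h}\,dt\le C\bigl(1+|\log h(t)|\bigr).
\end{equation}
The measure $\nu=-\dot h'\mu$ has the same null sets as $\mu$.

\begin{lemma}\label{lem:occ}
Assume (H1). For a Borel set $B\subset M$, let $\Theta_B(\xi)$ be the time spent in $B$ by the forward orbit of $\xi$. Then
\[
\int_M\Theta_B\,d\nu\le C\int_Bh\,d\mu .
\]
In particular, given Borel sets $B_j$, almost every $\xi$ satisfies $\Theta_{B_j}(\xi)\le j^2\int_{B_j}h\,d\mu$ for all large $j$.
\end{lemma}

\begin{proof}
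Let $\Phi_t$ be the flow. As $d\tau=h\,dt$ and $\mu$ is invariant, the left side equals
\[
\int_Bh(\xi)\int(-\dot h')(\Phi_{-t}\xi)\,dt\,d\mu(\xi),
\]
with the inner integral over those $t\ge0$ for which $\Phi_{-t}\xi$ exists. That integral is at most $\sup h'$. The last claim follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

Call $[T,2T]$, with $T=2^j$, the $j$th \emph{window}. Let $\XX_j\subset E\times\R^n\times E_0$ be Borel sets of Lebesgue measure $|\XX_j|$. By (H2), (H3) and Lemma \ref{lem:occ}, almost every orbit satisfies
\begin{equation}\label{eqn:BC}
\text{time in the $j$th window with }(\beta,\vec p,v)\in\XX_j\ \preceq\ |\XX_j|+1 .
\end{equation}
Denote by $p_*$ the null vector $(|\vec p\,|,\vec p\,)$.

\begin{lemma}\label{lem:apriori}
Let $f$ be a non-zero linear form and $K_0>0$. Almost every orbit of an admissible flow has the following properties.
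\begin{enumerate}[i)]
\item $1/\tau\preceq h\preceq1/\tau$.
\item At each time, all but at most one of the $w_i(\beta)$ are $\succeq\tau$. Moreover $\tau-|\vec\beta|\succeq\tau$.
\item Each late window contains an interval of length $\succeq\tau$ consisting of free points.
\item Each late interval $[\tau,\tau+\tau\ell^{-K_0}]$ contains a time at which $|f(p_*)|\succeq1/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each step $\eta$ denotes a sufficiently large negative power of $j$.

i) Let $J=-\ip\beta p$. Since $\beta+C(1+|v|)e'\in\CC$, hypothesis (H1) gives
\[
\dot J=-\ip pp-\ip\beta{\dot p}\le C(1+|v|)|\dot p| .
\]
So $J\preceq1$ by \eqref{eqn:BV} and (H3). In a late window we have $|\beta|\le4T$, and $\tilde\beta:=\beta+j^Ke'\in\CC$ for a suitable $K$. Write $\tilde\beta=\tilde\tau(1,z)$. Then $\tilde\tau\in[T,3T]$, the point $z$ lies in a fixed polytope $P$ in the closed unit ball, and
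\begin{equation}\label{eqn:ellipsoid}
\tilde\tau\,(|\vec p\,|-z\cdot\vec p\,)\le\tilde\tau\,(h-z\cdot\vec p\,)=-\ip{\tilde\beta}p\preceq1 .
\end{equation}
For $|z|<1$, the set $\{\vec p:|\vec p\,|-z\cdot\vec p\le s\}$ is an ellipsoid of volume $c_ns^n(1-|z|^2)^{-(n+1)/2}$. The polytope meets the unit sphere only at vertices, and every edge leaves such a vertex transversally to the sphere. Hence
\begin{equation}\label{eqn:cusp}
1-|z|\ge C^{-1}\dist(z,\text{vertices of }P),\qquad z\in P .
\end{equation}
The set of $(\beta,\vec p,v)$ obeying these bounds, with $|v|\preceq 1$ and $1-|z|\le\eta$, therefore has measure
\[
\preceq T\int_0^{C\eta}r^{-(n+1)/2}r^{n-1}\,dr\preceq T\eta^{(n-1)/2}.
\]
By \eqref{eqn:BC}, each late window contains a time with $1-|z|>\eta$. At that time \eqref{eqn:ellipsoid} gives $h\preceq1/T$. Similarly, the set where $|\beta|\le4T$, $|v|\preceq1$ and $|\vec p\,|\le\eta/T$ has measure $\preceq T\eta^n$, so each late window contains a time with $h>\eta/T$. As $h$ is monotone, i) follows.

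ii) By i), in the $j$th window the orbit lies in a box $|\beta|\le4T$, $|\vec p\,|\le j^K/T$, $|v|\le j^K$, whose measure is $\preceq T$. For $i\ne i'$, the part of the box where $|w_i(\beta)|,|w_{i'}(\beta)|\le2\eta T$ has measure $\preceq\eta^2T$. Suppose $w_i(\beta),w_{i'}(\beta)\le\eta T$ at some time in the window. Then $|w_i(\beta)|,|w_{i'}(\beta)|\le\eta T$, because $\tilde\beta\in\CC$. As $\beta$ is Lipschitz in $\tau$, the orbit spends a time at least $\eta T/C$ in that part of the box. This contradicts \eqref{eqn:BC}. Every vertex of $P$ lies on two facets, so the second claim follows from \eqref{eqn:cusp}.

iii) The part of the box where some $|w_i(\beta)|\le\eta T$ has measure $\preceq\eta T$. So all $w_i(\beta)$ exceed $\eta T$ at some time in the window, and the Lipschitz bound gives the interval.

iv) On the unit sphere, the set of $\omega$ with $|f(1,\omega)|\le s$ has measure $O(\sqrt s)$. Hence the part of the box where $|f(p_*)|\le\eta/T$ has measure $\preceq\sqrt\eta\,T$. Apply \eqref{eqn:BC} to the one or two windows which meet the interval.
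\end{proof}

\subsection{Composition of the Transitions}\label{sec:compose}

An orbit segment consisting of free points will be called a \emph{flight}, and a segment as in (H5) a \emph{transition}. In estimates indexed by $k$, the large variable is $T_k$.

\begin{proposition}\label{prop:sequence}
Almost every orbit of an admissible flow is eventually an infinite alternating sequence of flights and transitions. Let the $k$th transition be at the wall $i_k$, and let $t_k,T_k,y_k,p_k,v_k$ be the values of $t,\tau,y,p,v$ at its start. Then $i_{k+1}\ne i_k$,
\begin{equation}\label{eqn:nondeg}
T_k\preceq T_{k+1}-T_k\preceq T_k,\qquad \Delta(p_k)\succeq1/T_k,\qquad w_j(y_k)\succeq T_k\quad(j\ne i_k),
\end{equation}
and
\begin{equation}\label{eqn:recursion}
\begin{aligned}
p_{k+1}&=R_{i_k}p_k+O(T_k^{-\infty}),\\
y_{k+1}&=R_{i_k}\bigl(y_k+(t_{k+1}-t_k)p_k\bigr)+\phi_{i_k}(p_k)+O(T_k^{-\varepsilon}),\\
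v_{k+1}&=v_k+\psi_{i_k}(p_k)+O(T_k^{-\varepsilon}).
\end{aligned}
\end{equation}
On each flight, $p$, $v$ and $y-tp$ are constant up to negligible errors.
\end{proposition}

\begin{proof}
Consider a flight which starts at a late time $T$ and lasts a time $\succeq T$. One exists by Lemma \ref{lem:apriori} iii). Continue it for as long as the orbit is free. By (H4) and Lemma \ref{lem:apriori} i), $p$ is constant on it up to $O(T^{-\infty})$. As $h\preceq1/\tau$, the flight must end at a time $\preceq T$, and so its length in $t$ is $\preceq T^2$.

By (H1), $p-p_*$ is negligible on the flight. Lemma \ref{lem:apriori} iv), applied to the forms $f$ and $f\circ R_i$ with $f\in\mathcal F$, gives
\[
\Delta(p)\succeq1/T,\qquad \Delta(R_ip)\succeq1/T\quad\text{for all }i .
\]
Hence $\dot v$ is negligible by (H4), and the last claim holds for this flight. At its end $w_i(y)=\ell^2$ for some $i$. Here $w_i(p)<0$, since $|w_i(p)|/h\succeq1$ whilst $d\ell^2/d\tau\preceq1/\tau$. The other $w_j(y)$ are $\succeq\tau$ by Lemma \ref{lem:apriori} ii). Thus (H5) applies.

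After the transition the orbit is free, $\Delta(\bar p)\succeq1/\tau$ and $w_i(\bar p)>0$. So $\dot v$ is again negligible and $w_i(y)-\ell^2$ increases for as long as the orbit is free. The new flight can only end at another wall. It therefore lasts a time $\succeq\tau$, with an exponent fixed by Lemma \ref{lem:apriori} ii) alone. The argument can then be repeated indefinitely with the same exponents.
\end{proof}

By \eqref{eqn:nondeg}, the number of transitions in a window is $\preceq1$. Consequently
\begin{equation}\label{eqn:sums}
k\preceq1,\qquad \sum_{j\ge k}(\log T_j)^KT_j^{-s}\preceq T_k^{-s}\quad\text{for fixed }K\text{ and }s>0 .
\end{equation}
The recursion \eqref{eqn:recursion} will be solved by unfolding the reflections. Their products have large norm, and the next lemma shows that this is harmless modulo the direction of motion.

\begin{lemma}\label{lem:lorentz}
Let $g$ be a Lorentz transformation preserving the future cone, $q$ a future null vector and $d\in E$. Then
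\[
\dist(gd,\R gq)\le|d|+\frac{2\|g\|\,|\ip dq|}{\max(q^0,(gq)^0)} .
\]
\end{lemma}

\begin{proof}
Suppose $\ip dq=0$, and subtract from $gd$ the multiple of $gq$ which removes its zeroth component. The Euclidean norm of the result equals its Lorentz norm, which is $\ip dd^{1/2}\le|d|$. In general, $d$ is made orthogonal to $q$ by subtracting $se$ with $|s|=|\ip dq|/q^0$, or $sg^{-1}e$ with $|s|=|\ip dq|/(gq)^0$. Either costs at most $2\|g\||s|$, as $\|g^{-1}\|=\|g\|\ge1$.
\end{proof}

\begin{proposition}\label{prop:shadow}
For an orbit as in Proposition \ref{prop:sequence}, put $g_k=R_{i_1}\cdots R_{i_{k-1}}$. Then $g_kp_k$ converges to a future null vector $q$, and $q_k:=g_k^{-1}q=p_k+O(T_k^{-\infty})$. There is $\lambda>0$ such that, for large $k$, the lines $L_k=g_k^{-1}(\lambda e+\R q)$ meet $\CC$ in the successive segments of a billiard trajectory $b$. It satisfies $|\beta(\tau)-b(\tau)|\preceq1$.
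\end{proposition}

\begin{proof}
We first bound $g_k$. By Lemma \ref{lem:apriori} ii), $\beta=\rho\hat\beta$ with $\hat\beta\in\mathbb H^n$ and $\rho\succeq\tau$. Let $d_{\mathbb H}$ be the hyperbolic distance, and let a subscript $k$ denote the value at $t_k$. As $\dot\beta$ is future timelike, the speed of $\hat\beta$ is at most $\dot\rho/\rho$. Hence
\[
d_{\mathbb H}(g_k\hat\beta_k,g_{k+1}\hat\beta_{k+1})\le2|w_{i_k}(\hat\beta_k)|+\log(\rho_{k+1}/\rho_k).
\]
The first term is $\preceq1/T_k$, so $d_{\mathbb H}(e,g_k\hat\beta_k)\le\log\rho_k+C$ by \eqref{eqn:sums}. Also $d_{\mathbb H}(e,\hat\beta_k)\le\log(2T_k/\rho_k)$. It follows that
\begin{equation}\label{eqn:norm}
\|g_k^{\pm1}\|=\exp d_{\mathbb H}(e,g_ke)\le CT_k .
\end{equation}
By \eqref{eqn:recursion} and \eqref{eqn:sums}, the limit $q$ exists and $q_k-p_k$ is negligible. In particular $q_k^0>0$ for large $k$, and $\ip qq=\ip{q_k}{q_k}\to0$. So $q$ is future null. As $|q_k|\preceq1/T_k$, Lemma \ref{lem:lorentz} gives
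\begin{equation}\label{eqn:transport}
\dist(g_kd,\R q)\preceq|d|\qquad\text{uniformly in }d\in E .
\end{equation}

Next, write
\begin{equation}\label{eqn:dk}
y_{k+1}=R_{i_k}y_k+(t_{k+1}-t_k)q_{k+1}+d_k,\qquad d_k=\phi_{i_k}(q_k)+O(T_k^{-\varepsilon}),
\end{equation}
so that $|d_k|\preceq1$. The numbers $J_k=-\ip{y_k}{q_k}$ satisfy $J_{k+1}-J_k=-\ip{d_k}{q_{k+1}}$. They therefore have a limit $J_\infty$, and $|J_k-J_\infty|\preceq1/T_k$. Lemma \ref{lem:apriori} gives $J_k\ge q_k^0(y_k^0-|\vec y_k|)\succeq1$, and so $J_\infty>0$. Set $\lambda=J_\infty/q^0$.

Modulo $\R q$ we have $g_ky_k\equiv y_1+\sum_{j<k}g_{j+1}d_j$. By \eqref{eqn:sums} and \eqref{eqn:transport}, $g_ky_k-\lambda e$ is congruent to a vector $D_k$ with $|D_k|\preceq1$. Moreover $\ip{D_k}q=J_\infty-J_k$. Lemma \ref{lem:lorentz}, applied to $g_k^{-1}$, yields
\[
\dist(y_k,L_k)\le|D_k|+CT_k|J_\infty-J_k|\preceq1 .
\]

Let $b_k$ be the point where $L_k$ meets $w_{i_k}=0$. It also lies on $L_{k+1}=R_{i_k}L_k$. As $|w_{i_k}(q_k)|\succeq|q_k|$, we have $|b_k-y_k|\preceq1$. By \eqref{eqn:nondeg}, for large $k$ the point $b_k$ is interior to its facet and $b_{k+1}^0>b_k^0$. So the segments $[b_k,b_{k+1}]$ form a billiard trajectory. On the flight ending at $t_{k+1}$, the distance from $\beta$ to $L_{k+1}$ is $\preceq1$. The final estimate follows, since transitions last a time $\preceq1$ and both curves are Lipschitz.
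\end{proof}

It could still happen that a set of orbits of positive measure follows a null set of billiard trajectories. The bound $|d_k|\preceq1$ does not exclude this. What does is that, up to a summable error, the shifts in \eqref{eqn:recursion} are functions on the cone of equilibria alone.

\begin{proposition}\label{prop:ac}
The preimage under $\xi\mapsto q(\xi)$ of a subset of measure zero of the light cone has measure zero.
\end{proposition}

\begin{proof}
Negligible errors will only be used in the form $O(T_k^{-20})$. The points to which Proposition \ref{prop:shadow} applies can be divided into countably many sets $S$ with the following properties. All the preceding estimates hold on $S$ with the same constants, from the same index $k_0$ onwards. The walls $i_1,\dots,i_{k_0}$ are the same throughout $S$. The quantities $\lambda^{\pm1}$, $(q^0)^{\pm1}$, $y_{k_0}$ and $v_{k_0}$ are bounded on $S$. By a covering argument it suffices to prove, for $\xi\in S$ and small $r$, that
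\begin{equation}\label{eqn:ball}
\nu^*\{\xi'\in S:|q'-q|\le r\}\le Cr^n ,
\end{equation}
uniformly in $\xi$. Here $\nu^*$ is outer measure and primes refer to the orbit of $\xi'$. Let $k$ be the last index with $T_k\le r^{-1/10}$ and put $T=T_k$. Then $T^{-11}\le r\le T^{-10}$.

We claim that $i_j'=i_j$, and that $T'_j$ is comparable to $T_j$, for $k_0\le j\le k+1$. Suppose inductively that $g_j'=g_j$. By \eqref{eqn:norm}, $|q_j'-q_j|\le CT_jr$. The lines $L_j/\lambda$ and $L_j'/\lambda'$ both pass through $g_j^{-1}e$, which has norm at most $CT_j$, and the angle between them is $\preceq T_j^2r$. So near $b_j/\lambda$ they are $\preceq T_j^3r$ apart. The first line leaves $\CC$ at that point, at an angle $\succeq1$ and at a distance $\succeq T_j$ from the other walls. The second therefore leaves $\CC$ through the same facet and within a bounded distance. Its exit point is $b_j'/\lambda'$, and the claim follows.

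Now subtract the equations \eqref{eqn:dk} for the two orbits. For $k_0\le j\le k$, the quantities
\[
|\phi_{i_j}(q_j')-\phi_{i_j}(q_j)|,\qquad |\psi_{i_j}(q_j')-\psi_{i_j}(q_j)|,\qquad (t'_{j+1}-t'_j)|q'_{j+1}-q_{j+1}|
\]
are $\preceq T_j^3r\le T_j^{-7}$. Hence
\[
y'_{j+1}-y_{j+1}\in R_{i_j}(y_j'-y_j)+\R q_{j+1}+O(T_j^{-\varepsilon}),\qquad
v'_{j+1}-v_{j+1}=v_j'-v_j+O(T_j^{-\varepsilon}).
\]
By \eqref{eqn:sums} and \eqref{eqn:transport} the errors have bounded sum after unfolding. Thus, on the flight of $\xi'$ which ends at $t'_{k+1}$,
\begin{equation}\label{eqn:tube}
|g_{k+1}p_*-q|\le2r,\qquad \dist\bigl(g_{k+1}(y-y_{k+1}),\R q\bigr)\le C,\qquad |v-v_{k+1}|\le C .
\end{equation}

Let $\XX$ be the set of $(\beta,\vec p,v)$ which satisfy \eqref{eqn:tube} and $\sqrt T\le w_{i_k}(y)\le2\sqrt T$. It does not depend on $\xi'$. Put $\omega=w_{i_k}(q_{k+1})>0$ and $\Lambda=\sqrt T\,q^0_{k+1}/\omega$, and note that $\Lambda\ge\sqrt T/C$. The flight crosses the whole slab, so by (H3) the orbit of $\xi'$ spends a time at least $\Lambda/2$ over $\XX$ and outside $\EE$.

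The measure of $\XX$ may be computed in the variables $(y,\vec p,v)$, in which it is a product. Since $d\vec p/|\vec p\,|$ is Lorentz invariant on the cone, the factor in $\vec p$ has measure at most $Cq_{k+1}^0r^n$. The map $g_{k+1}$ preserves volume. It takes the factor in $y$ to a part of a cylinder with axis $q$ and bounded cross-section, which meets each line parallel to $q$ in a length at most $|q|\sqrt T/\omega$. So $|\XX|\le C\Lambda r^n$. Now (H2), Lemma \ref{lem:occ} and Markov's inequality give \eqref{eqn:ball}.
\end{proof}

Call $\CC$ a \emph{Coxeter chamber} if the group $\Gamma$ generated by the $R_i$ is discrete and has the table as a fundamental domain. The results of this section combine as follows.

\begin{thm}\label{thm:general}
For almost every orbit of an admissible flow there is a billiard trajectory $b$, with infinitely many reflections and null momenta $q_{k+1}=R_{i_k}q_k$, such that:
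\begin{enumerate}[i)]
\item $|\beta(\tau)-b(\tau)|\preceq1$ and $1/\tau\preceq h\preceq1/\tau$.
\item Apart from transitions lasting a time $\preceq1$, the momentum $p$ takes the successive values $q_k$ up to $O(\tau^{-\infty})$.
\item At each time, all but at most one of the $w_i(\beta)$ are $\succeq\tau$.
\end{enumerate}
Moreover:
\begin{enumerate}[i)]
\setcounter{enumi}{3}
\item Given a set of null directions of measure zero, for almost every orbit no $q_k$ has its direction in that set.
\item If $\CC$ is a Coxeter chamber then, for almost every orbit, the projection of $b$ to $\mathbb H^n$ is equidistributed with respect to arclength in the unit tangent bundle of the table.
\end{enumerate}
\end{thm}

\begin{proof}
Properties i)--iii) are contained in Lemma \ref{lem:apriori} and Propositions \ref{prop:sequence} and \ref{prop:shadow}. As $\Gamma$ is countable, iv) follows from Proposition \ref{prop:ac}. In the Coxeter case, $b$ projects to the image in $\Gamma\backslash\mathbb H^n$ of a geodesic ray with endpoint $\R q$. The geodesic flow of a hyperbolic orbifold of finite volume is ergodic \cite{Ho}, and whether a ray is equidistributed depends only on its endpoint. By Birkhoff's theorem the exceptional endpoints have measure zero, so v) follows from iv).
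\end{proof}

\section{Asymptotic Properties of Some Homogeneous Cosmologies}\label{sec:cosmo}

It remains to verify Definition \ref{def:adm} in the two cases of interest. In the first the walls are fixed and $v=0$. In the second the Codazzi constraint moves the walls, and the main task is to bound their drift.

\subsection{Case 1: Toda Systems}

Let $f_1,\dots,f_N$ be distinct non-zero linear forms on $E$ and let $c_1,\dots,c_N>0$. The Toda system at zero energy is
\begin{equation}\label{eqn:toda}
\ddot\beta=2\sum_a c_a\me^{-2f_a(\beta)}f_a,\qquad \ip{\dot\beta}{\dot\beta}+2V(\beta)=0,\qquad V=\sum_ac_a\me^{-2f_a}.
\end{equation}
The singularity is approached when $\dot\beta$ is future directed. Such solutions are parametrised by the initial values of $(\beta,\vec p\,)$.

\begin{thm}\label{thm:toda}
Suppose that $\CC=\{f_1\ge0,\dots,f_N\ge0\}$ is a chamber. Then the conclusions of Theorem \ref{thm:general} hold for Lebesgue almost every future directed solution of \eqref{eqn:toda}.
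\end{thm}

\begin{proof}
Each $f_a$ is a non-negative combination of the $w_i$, and each $w_i$ is a positive multiple of some $f_a$. In particular $h=(|\vec p\,|^2+2V)^{1/2}$ is non-increasing. For arbitrary $h_0$, the flow on $M=\{h<h_0\}$ is forward complete and preserves the Liouville measure $\mu=h^{-1}d\beta\,d\vec p$. Take $E_0=0$, $\EE=\emptyset$ and $\mathcal F=\{w_i\}$. The bound $2V\le h^2$ gives $w_i(\beta)\ge-C$, and pairing $\dot p$ with $e'$ shows that $|\dot p|$ is comparable to $V$. Hypotheses (H1)--(H4) follow.

For (H5), let $f_a=\alpha w_i$ be the smallest multiple of $w_i$ among the forms. A larger multiple $\alpha'w_i$ contributes to $\dot p$ a term parallel to $w_i$ of size $O(h^{2\alpha'/\alpha})$. This is $O(\tau^{-2-2\varepsilon})$ for small $\varepsilon$. Every remaining form involves another wall, so its contribution stays negligible for any time $\preceq1$. Lemma \ref{lem:wall} applies with $X=\beta$ and $c^2=2c_a$, and the transition lasts a time at most $h\bar t\preceq1$. None of the exponents depends on $h_0$.
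\end{proof}

Two families of spacetimes will now be reduced to \eqref{eqn:toda}. Non-diagonal models of this kind were proposed as examples of chaos in \cite{DDH}. Let $\omega^1,\dots,\omega^d$ be an invariant coframe on a unimodular Lie group, and consider
\[
-\det G\,dt^2+G_{ij}\omega^i\omega^j,\qquad G=U^{T}\diag(\me^{-2\beta_1},\dots,\me^{-2\beta_d})\,U,
\]
with $U(t)$ upper triangular and unipotent. Give $\R^d$ the Lorentzian form $\sum\beta_i^2-(\sum\beta_i)^2$. The two settings are the following.
\begin{enumerate}[(a)]
\item Vacuum, with $d\ge4$, $d\omega^1=\omega^{d-1}\wedge\omega^d$ and the other $\omega^i$ closed. Put $f=2\beta_1+\beta_2+\dots+\beta_{d-2}$.
\item Eleven-dimensional supergravity on a torus, so $d=10$, with a purely electric field whose conserved momentum is a non-zero multiple of $\partial_1\wedge\partial_2\wedge\partial_3$. Put $f=\beta_1+\beta_2+\beta_3$.
\end{enumerate}
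The Chern--Simons term does not contribute in (b). In both settings the evolution equations and the Hamiltonian constraint are the zero energy equations of the Lagrangian \cite{DHN}
\[
\ip{\dot\beta}{\dot\beta}+\frac12\sum_{i<j}\me^{2(\beta_j-\beta_i)}B_{ij}^2-c\,\me^{-2f(\beta)},\qquad B=\dot UU^{-1},\quad c>0 .
\]
A commutator of strictly upper triangular matrices vanishes on the first superdiagonal. Hence, for any constants $P_i\ne0$, the equations for $U$ are solved by
\begin{equation}\label{eqn:tri}
B_{i,i+1}=P_i\,\me^{-2(\beta_{i+1}-\beta_i)},\qquad B_{ij}=0\quad(j>i+1).
\end{equation}
The second fundamental form is then tridiagonal in the associated orthonormal frame. The momentum constraint is empty in (b). In (a) it asks that the entries $(1,d-1)$ and $(1,d)$ vanish, which they do. What remains is \eqref{eqn:toda} with the forms $\beta_{i+1}-\beta_i$ and $f$. These are the simple roots of $AE_d$ in (a) and of $E_{10}$ in (b). They bound a Coxeter chamber in (a) when $d\le9$ \cite{DHJN}, and in (b) \cite{DH}. Theorem \ref{thm:toda} gives the following.

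\begin{corollary}\label{cor:higher}
In the family \eqref{eqn:tri}, almost every collapsing vacuum spacetime of dimension $5\le d+1\le10$ follows an equidistributed trajectory of the $AE_d$ billiard, in the sense of Theorem \ref{thm:general}. Likewise, almost every collapsing supergravity solution in this family follows an equidistributed trajectory of the $E_{10}$ billiard.
\end{corollary}

\subsection{Case 2: Bianchi Type $\VI$}

Consider an orthogonal perfect fluid whose pressure is $\gamma-1$ times its density, with $0<\gamma<2$, and put $\chi=3(2-\gamma)$. Take $n=2$, write $p=(h,s_+,s_-)$, and introduce the forms
\begin{gather*}
\alpha_1=-3s_++\sqrt3s_-,\qquad \alpha_2=-2\sqrt3s_-,\qquad \alpha_3=2h+2\sigma,\\
\sigma=s_++\sqrt3s_-,\qquad \delta=\alpha_2+\alpha_3=2h+2s_+ .
\end{gather*}
As vectors they satisfy
\[
\ip{\alpha_i}{\alpha_i}=12,\quad \ip{\alpha_1}{\alpha_2}=-6,\quad\ip{\alpha_1}{\alpha_3}=0,\quad\ip{\alpha_2}{\alpha_3}=-12,\quad -6e=2\alpha_1+4\alpha_2+3\alpha_3 .
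\]
The $w_i=\alpha_i/\sqrt{12}$ bound a Coxeter chamber containing $e$. Its table is the triangle with angles $\pi/3,\pi/2,0$. The Einstein equations are
\begin{equation}\label{eqn:VI}
\begin{gathered}
\dot p=x_1^2\alpha_1+x_2^2\alpha_2+x_3^2\alpha_3+a^2(4\alpha_2+3\alpha_3-2e)-\tfrac12\chi\varrho\,e,\\
\dot x_1=-\alpha_1(p)x_1,\qquad \dot x_2=-\alpha_2(p)x_2+8ax_3,\qquad \dot x_3=-\alpha_3(p)x_3-6ax_2,\\
\dot a=-\delta(p)a,\qquad \dot\varrho=-\chi h\varrho,
\end{gathered}
\end{equation}
with $h,x_1,a>0$ and $\varrho\ge0$, subject to the Gauss and Codazzi constraints
\[
F:=\ip pp+x_1^2+x_2^2+x_3^2+4a^2+\varrho=0,\qquad Q:=\sigma(p)-x_2x_3/a=0 .
\]
Indeed, put $d\tau=h\,dt$ and
\begin{equation}\label{eqn:hubble}
(\Sigma_+,\Sigma_-,\Sigma_2,\Sigma_\times,N_-,A)=(s_+,s_-,x_1,x_2,x_3,a)/h,\qquad \Omega=\varrho/h^2 .
\end{equation}
This gives equations (2.2) and (2.8)--(2.11) of \cite{HHW}, whose time variable is $-\tau$. The function $h$ is proportional to the Hubble scalar times the spatial volume density. Below, a form used as a scalar is evaluated at $p$.

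Define $\beta$, with $\dot\beta=p$, through
\[
x_1=\me^{-\alpha_1(\beta)},\qquad a=\me^{-\delta(\beta)},\qquad \varrho=\varrho_0\,\me^{-\chi\tau},
\]
where $\varrho_0=1$ for a fluid. In vacuum $\varrho_0=0$, and $\tau=\beta^0$ is adjoined as an extra variable. Let $M$ be the set of $(\beta,p,x_2,x_3)\in\R^8$ with $F=Q=0$ and $0<h<1/2$. It has the global coordinates $(\beta,s_-,x_2,x_3)$. As $h$ decreases, the flow on $M$ is forward complete.

Although no Hamiltonian is available, there is an invariant measure. The divergence of the vector field on $\R^8$ is $-\delta=\dot a/a$, so $a^{-1}d\beta\,dp\,dx_2\,dx_3$ is invariant. A calculation gives
\[
\dot\sigma=8x_3^2-6x_2^2,\qquad \dot Q=0,\qquad \dot F=-4a^2Q .
\]
Hence $dF\wedge dQ$ is invariant along $M$. Dividing by it shows that the flow on $M$ preserves
\[
\mu=\frac{d\beta\,ds_-\,dx_2\,dx_3}{ah}.
\]

The variables $x_2,x_3$ can change sign, so their logarithms cannot serve as distances to the walls. Instead put
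\[
Y_i=-\tfrac12\log(x_i^2+a^2)\ge0\quad(i=2,3),\qquad \theta_2=\frac{a^2}{x_3^2+a^2},\qquad \theta_3=\frac{a^2}{x_2^2+a^2}.
\]
The Codazzi constraint gives
\begin{equation}\label{eqn:Y}
\dot Y_2=\alpha_2+(\alpha_3-8\sigma)\theta_3,\qquad \dot Y_3=\alpha_3+(\alpha_2+6\sigma)\theta_2,\qquad \sigma^2\theta_i\le x_i^2 .
\end{equation}
Take $E_0=\R\alpha_3$, on which $\alpha_1$ and $\delta$ vanish, and
\begin{gather*}
v=\tfrac1{24}\bigl(\alpha_2(\beta)-\alpha_3(\beta)+Y_3-Y_2\bigr)\alpha_3,\\
\EE=\{|\sigma|\le a\},\qquad \mathcal F=\{w_1,w_2,w_3,\sigma,\sigma\circ R_2,\sigma\circ R_3\}.
\end{gather*}
Then
\begin{equation}\label{eqn:v}
|\dot v|\le Ch(\theta_2+\theta_3),\qquad \me^{-4\alpha_i(y)}=(x_i^2+a^2)\theta_i\quad(i=2,3).
\end{equation}
Moreover $x_i^2=(\sigma^2+x_i^2)\theta_i\le\theta_i$, because $\sigma^2+x_i^2\le4h^2<1$. It follows that
\begin{equation}\label{eqn:sizes}
|x_i|\le\me^{-\alpha_i(y)}\le1\quad(i=1,2,3),\qquad a=\me^{-\alpha_2(y)-\alpha_3(y)} .
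\end{equation}

\begin{lemma}
The flow on $M$ satisfies (H1), (H2), (H4) and (H5).
\end{lemma}

\begin{proof}
In $\dot p$, each of $x_i^2,a^2,\varrho$ multiplies a non-zero, non-negative combination of the $w_i$. Together with $F=0$ and \eqref{eqn:sizes}, this gives (H1). Hypothesis (H4) follows from \eqref{eqn:Y}--\eqref{eqn:sizes}.

For (H2), fix $\beta$ and $s_-$. The map $(x_2,x_3)\mapsto(s_+,\alpha_3(v))$ has Jacobian of absolute value
\[
\frac1{2a}\left(\frac{x_2^2}{x_2^2+a^2}+\frac{x_3^2}{x_3^2+a^2}\right).
\]
Outside $\EE$ we have $|x_2x_3|>a^2$, so this is at least $1/(4a)$. There the map is at most two-to-one, since $v$ is strictly monotone on each branch of a hyperbola $x_2x_3=\text{const}$. This gives (H2).

Now take a point as in (H5). By \eqref{eqn:v}, $y$ is Lipschitz in $\tau$. So for any time $\preceq1$, the quantities $a$, $\varrho$ and $x_j$ with $j\ne i$ remain $O(\me^{-\sqrt\tau})$. If $i=1$ then $\dot\sigma$ is negligible, and hence so is $\dot v$. Lemma \ref{lem:wall} applies with $X=y$, $\alpha=\sqrt{12}$ and $c=1$, and we take $\psi_1=0$.

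If $i=2$ or $3$, define $X\in\beta+E_0$ by $\alpha_i(X)=-\log|x_i|$. Whenever $x_2,x_3$ are negligible and $|\sigma|\succeq1/\tau$, the ratios $a/|x_2|=|x_3/\sigma|$ and $a/|x_3|=|x_2/\sigma|$ are negligible. Then \eqref{eqn:v} gives
\begin{equation}\label{eqn:chart}
y=X+c_i(p)+O(\tau^{-\infty}),\qquad c_i(p)=\tfrac1{24}(-1)^{i+1}\log|\sigma(p)|\;\alpha_3 .
\end{equation}
This holds initially, so $w_i(X)=\ell^2+O(\ell)$ there. As long as $w_i(X)\le4\ell^2$ the ratio $a/|x_i|$ is negligible, and by \eqref{eqn:VI} so is $\dot X-p$. Lemma \ref{lem:wall} applies, again with $\alpha=\sqrt{12}$ and $c=1$. As $\sigma\circ R_i\in\mathcal F$, equation \eqref{eqn:chart} also holds at the end of the transition. Thus (H5) holds with
\[
\phi_i(p)=-\tfrac{2}{\sqrt{12}}\log|2w_i(p)|\;w_i+c_i(R_ip)-R_ic_i(p),\qquad \psi_i(p)=c_i(R_ip)-c_i(p).\qedhere
\]
\end{proof}

The formula for $\psi_i$ shows that one transition can displace the walls very far if it ends with $\sigma$ close to zero. To prove (H3), a crude volume estimate is first used to keep $\sigma$ away from zero. Two integrations by parts, in the manner of a Morawetz estimate, then bound the drift.

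\begin{lemma}
The flow on $M$ satisfies (H3).
\end{lemma}

\begin{proof}
On $\EE$ one of $|x_2|,|x_3|$ is at most $a$, so $\theta_2+\theta_3\ge1/2$. By \eqref{eqn:v} it suffices to prove that, on almost every orbit,
\begin{equation}\label{eqn:goal}
\int_T^{2T}(\theta_2+\theta_3)\,d\tau=O(\log^2T),\qquad T=2^j .
\end{equation}

Let $B_j=\{|\beta|\le4T,\ |\sigma|\le T^{-5}\}$. On this set $|x_2x_3|\le aT^{-5}$, $|x_2|,|x_3|,|s_-|\le1$ and $\me^{-CT}\le a\le1$. For fixed $\beta$ and $s_-$, the admissible $(x_2,x_3)$ therefore fill an area at most $CaT^{-4}$. Hence $\int_{B_j}h\,d\mu\le C/T$. By Lemma \ref{lem:occ}, which uses only (H1), almost every orbit has $|\sigma|>T^{-5}$ in each late window, except for a time at most $1$.

As $|\sigma|\le2h$ and $h$ is monotone, $|\log h|=O(\log T)$ in the window. Put $W=|\ip pp|/h^2$, so that $x_i^2\le Wh^2$. By \eqref{eqn:BV},
\begin{equation}\label{eqn:var}
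\int_T^{2T}W\,d\tau+\operatorname{Var}_{[T,2T]}(p/h)=O(\log T).
\end{equation}
Let $L=6\log T$ and $Z_i=\min(Y_i,L)\in[0,L]$. Where $Y_i\ge L$ and $|\sigma|>T^{-5}$, \eqref{eqn:Y} gives $\theta_i\le T^{-2}$. So in \eqref{eqn:goal} each $\theta_i$ need only be integrated over $\{Y_i<L\}$. For any Lipschitz function $\varphi$, integration by parts and \eqref{eqn:var} give
\begin{equation}\label{eqn:parts}
\int_T^{2T}\varphi(p/h)\,\frac{dZ_i}{d\tau}\,d\tau=O(\log^2T).
\end{equation}

Consider $\theta_3$ first. If $\sigma=0$ then $\alpha_3=2h$ and $|s_+|\le\sqrt3h/2$, so $\delta\ge(2-\sqrt3)h$. By compactness there is $c>0$ such that $|\sigma|\le2ch$ implies $\alpha_3\ge ch$ and $\delta+6\sigma\ge ch$. By \eqref{eqn:Y}, $\dot Y_3$ is a convex combination of these two quantities, and so $dY_3/d\tau\ge c$ there. Take $\varphi=\max(2c-|\sigma|/h,0)$ and $i=3$ in \eqref{eqn:parts}. The integrand is non-negative, and is at least $c^2$ where $Y_3<L$ and $|\sigma|\le ch$. That set thus has length $O(\log^2T)$. Where $|\sigma|>ch$ we have $\theta_3\le W/c^2$. Hence $\int\theta_3\,d\tau=O(\log^2T)$.

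For $\theta_2$, note that $dY_2/d\tau=\alpha_2/h+O(\theta_3)$. Taking $\varphi=\alpha_2/h$ and $i=2$ in \eqref{eqn:parts} gives
\[
\int_{\{Y_2<L\}}(\alpha_2/h)^2\,d\tau=O(\log^2T).
\]
The forms $\alpha_2,\sigma$ are coordinates on the plane of $(s_+,s_-)$, so $h^2\le C(\alpha_2^2+\sigma^2)+Wh^2$. Multiplying by $\theta_2\le1$ and using \eqref{eqn:Y} yields $\theta_2\le C((\alpha_2/h)^2+W)$. This proves \eqref{eqn:goal}.
\end{proof}

Let $\mathcal D$ be the state space of the variables \eqref{eqn:hubble}, with $\Sigma_2,A,\Omega\ge0$. It has dimension five, and its vacuum boundary has dimension four. The \emph{past attractor} is the smallest closed set which contains the limit set, as $\tau\to\infty$, of almost every orbit. The conjectured attractor of \cite{HHW} is
\[
\mathcal A=\{\Omega=A=\Sigma_2\Sigma_\times=\Sigma_2N_-=\Sigma_\times N_-=0\}.
\]
Recall that the Kasner exponents are, up to order, $(-u,1+u,u+u^2)/(1+u+u^2)$ for a parameter $u\ge1$. The \emph{Kasner map} sends $u$ to $u-1$ if $u\ge2$, and otherwise to $1/(u-1)$, in which case an \emph{era} ends.

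\begin{thm}\label{thm:bianchi}
Let $0<\gamma<2$. Lebesgue almost every orbit in $\mathcal D$, and Lebesgue almost every orbit in its vacuum boundary, has the following properties as $\tau\to\infty$.
\begin{enumerate}[i)]
\item For a constant $K$ and all large $\tau$,
\[
\Omega+A+|\Sigma_2\Sigma_\times|+|\Sigma_2N_-|+|\Sigma_\times N_-|\le\exp\left(-\tau/(\log\tau)^K\right).
\]
\item The curve $\int(1,\Sigma_+,\Sigma_-)\,d\tau$ stays within $(\log\tau)^K$ of an equidistributed billiard trajectory.
\item There are infinitely many Kasner epochs. Their parameters between successive $N_-$ transitions follow a single orbit of the Kasner map, up to $O(\tau^{-\infty})$. Its eras of length $k$ have frequency $\log_2\bigl(1+\frac1{k(k+2)}\bigr)$.
\item Up to the signs of $\Sigma_\times$ and $N_-$, every point of $\mathcal A$ is a limit point of the orbit.
\end{enumerate}
In particular, the past attractor is $\mathcal A$, both for a fluid and in vacuum.
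\end{thm}

\begin{proof}
The two lemmas show that the flow on $M$ is admissible. The map \eqref{eqn:hubble} is a submersion of $M$ onto a subset of full measure of $\mathcal D$ if $\varrho_0=1$, and of the vacuum boundary if $\varrho_0=0$. So almost every orbit has a lift to which Theorem \ref{thm:general} applies. This gives ii). Property i) follows from parts i) and iii) of that theorem, together with (H3), \eqref{eqn:sizes} and $\varrho\le\me^{-\chi\tau}$.

The Kasner exponents of a null vector are $\frac13(1-2\Sigma_+)$ and $\frac13(1+\Sigma_+\pm\sqrt3\Sigma_-)$. The reflections $R_1,R_2$ permute them, and $R_3$ acts on an incoming vector by the Kasner map. Since $R_1,R_2$ preserve $h$ and $h\to0$, the reflection $R_3$ occurs infinitely often. So the parameters of the $q_k$ form an exact orbit of the Kasner map. They are $\preceq1$, because each flat Kasner direction lies on a wall and $\Delta(q_k)\succeq|q_k|$. Hence they differ negligibly from those of $(p_k)_*$. The era lengths are the partial quotients of the initial parameter. Almost every real number has the stated Gauss--Kuzmin frequencies, so iii) follows from Theorem \ref{thm:general} iv).

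For iv), take a point of $\mathcal A$ off the Kasner circle, so that exactly one $x_i/h$ is non-zero. The vector $\hat p=(1,\Sigma_+,\Sigma_-)$ is timelike. It lies on the segment from a null vector $\hat q$, with $w_i(\hat q)<0$, to $R_i\hat q$. By equidistribution there is a subsequence with $i_k=i$ along which the direction of $q_k$ tends to that of $\hat q$. During these transitions $\dot p$ is parallel to $w_i$, and $p$ runs from $q_k$ to $R_iq_k$, up to negligible errors. So $p/h$ comes arbitrarily close to $\hat p$, and the constraint $F=0$ determines the limit of $|x_i|/h$. The Kasner circle is included because the limit set is closed.

By i), the past attractor is contained in $\mathcal A$. It is invariant under the symmetry $(\Sigma_\times,N_-)\mapsto-(\Sigma_\times,N_-)$ of the equations, so by iv) it equals $\mathcal A$.
\end{proof}

\begin{remark}
An exceptional set is unavoidable, as the Robinson--Trautman equilibrium of \cite{HHW} has $A>0$ and $\Sigma_2>0$. No claim is made about orbits which are generic in the sense of Baire.
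\end{remark}

\end{document}
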